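\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainconj}{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\I}{\mathbb I}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cofib}{\operatorname{cofib}}
\newcommand{\hS}{\widehat S}
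\title{The generating hypothesis holds in mod $2$ homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a map between finite spectra that is zero on stable homotopy groups is zero on mod $2$ homology. This is the Adams filtration zero case of Freyd's generating hypothesis at the prime $2$, with no restriction on the source or the target. A map that is nonzero on mod $2$ homology is in fact nonzero on $\pi_k$ for a set of $k$ of positive lower density.

The result follows from a splitting theorem for the sphere. For each $w$, the spectrum $\Sigma^kH\F_2$ is a retract of the Postnikov section $\tau_{[k-w,k+w]}S$ for a set of $k$ of positive lower density. We construct these summands from higher roots of unity in the telescopic sphere and detect them with Real bordism.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

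\section{Introduction}\label{sec:intro}

\subsection{The generating hypothesis and homology}

A map of spectra is a \emph{ghost} if it induces zero on every homotopy group. The following conjecture is due to Freyd~\cite{Freyd}.

\begin{mainconj}[Generating Hypothesis]\label{conj:gh}
Every ghost between finite spectra is null-homotopic.
\end{mainconj}

It would embed the homotopy category of finite spectra fully faithfully into modules over $\pi_*S$, and it would force the $p$-complete stable stems to be a self-injective ring \cite{Freyd,Hovey,SS}.

Several close relatives of the conjecture are now known to be false. Ma and Xu~\cite{MX} construct ghosts for $BP_*BP$-comodules, both globally and at each positive height, and for cellular $\mathbb C$-motivic spectra. Ma, Shi, Xu, and Zhang~\cite{MSXZ} construct ghosts on finite $G$-spectra for every nontrivial finite group $G$. For the classical conjecture, the closest positive result in the literature is due to Devinatz~\cite{Dev90}: at an odd prime, a ghost from a finite spectrum to the sphere is null after $E(1)$-localization. A program of Devinatz and Hopkins aims to extend this to all heights through Gross--Hopkins duality, again with the sphere as target~\cite{Dev98}.

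\medskip
\noindent\textbf{The main theorem.}
Maps between finite spectra carry the Adams filtration, whose first layer is the effect on homology. We prove Conjecture~\ref{conj:gh} on this layer at the prime $2$.

\begin{theorem}[Homotopy detects homology]\label{thm:main}
Let $f:X\to Y$ be a map of finite spectra, or of $2$-local finite spectra, with $H_*(f;\F_2)\ne0$. Then $\pi_k(f)\otimes\Z_{(2)}\neq0$ for a set of positive integers $k$ of positive lower density. In particular, every ghost between finite spectra is zero on mod $2$ homology.
\end{theorem}

The target has to be finite. By the Kahn--Priddy theorem~\cite{KP}, the inclusion of $S$ into the cofiber of the transfer $\Sigma^\infty\R P^\infty\to S$ is $2$-locally zero on $\pi_k$ for all $k>0$, but it is nonzero on homology. The next corollary shows that no finite spectrum can play the role of $\R P^\infty$.

\begin{corollary}\label{cor:main}
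Let $f:X\to Y$ be a map of $2$-local finite spectra.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item If $\pi_k(f)$ is surjective for all $k>0$ outside a set of density zero, then $H_*(f;\F_2)$ is surjective. The same holds with ``injective'' in place of ``surjective.''
\item If $f$ is a ghost, then $K(m)_*(f)=0$ for all sufficiently large $m$.
\end{enumerate}
\end{corollary}

\subsection{Eilenberg--Mac Lane summands of the sphere}

Write $H=H\F_2$, and let $H^{(d)}$ be the $d$-skeleton of a connective CW structure of finite type on $H$ with a single $0$-cell. Theorem~\ref{thm:main} is a consequence of the following statement about the stable stems.

\begin{theorem}[Eilenberg--Mac Lane summands]\label{thm:summand}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item Let $d\geq1$. For a set of $k$ of positive lower density, there is a class $y\in\pi_kS$ that extends over $\Sigma^kH^{(d)}$ and has nonzero image in $\pi_kH^{(d)}$.
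\item Let $w\geq0$. For a set of $k$ of positive lower density, $\Sigma^kH$ is a retract of the Postnikov section $\tau_{[k-w,k+w]}S$.
\end{enumerate}
\end{theorem}

Informally, $y$ is killed by all products and Toda brackets of small degree, and it is not the value of any of them. The proof has three steps. All three take place at one chromatic height $n$, which is large compared with $d$.

\smallskip
\noindent\textbf{The classes.}
The suspension spectrum of $K(\Z/2,n)$ agrees with $\Sigma^nH$ through about $n$ dimensions. By the work of Carmeli, Schlank, and Yanovski~\cite{CSY2}, it is also $T(n)$-locally a sphere. Its bottom class therefore generates a $v_n$-periodic family whose members extend over $H^{(d)}$. This class was used by Ravenel and Wilson in their proof of the Conner--Floyd conjecture~\cite{RW}, and the $K(n)$-local form of the construction was developed by Westerland~\cite{Wes}.

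\smallskip
\noindent\textbf{Detection.}
We show that the family is indecomposable in the monochromatic sphere $M_nS$ when $n+1$ is highly divisible by $2$. Gorenstein duality for $BP\R\langle n\rangle$, due to Greenlees and Meier~\cite{GM}, converts the problem into one about the bottom class of a twisted homotopy orbit spectrum of Real bordism. The congruence on $n$ makes the twist approximately that of $\R P_{-1}^\infty$, as in Lin's theorem~\cite{Lin}. The bottom class then comes from the geometric fixed points $MO$, which is a sum of copies of $H$. For earlier uses of Real bordism to detect classes in the sphere, see~\cite{HK,LSWX}.

\smallskip
\noindent\textbf{Survival.}
A class that is nonzero in $M_nS$ can still vanish in the sphere. We show that, within a fixed periodic family, this happens only in a set of degrees of density zero. The main input is a bound on the cohomology of the Morava stabilizer group that is polynomial in the logarithms of the exponents of an invariant ideal.

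\begin{remark}\label{rem:scope}
Conjecture~\ref{conj:gh} remains open. We prove nothing about maps of positive Adams filtration, and so nothing about the classical lifts of the ghosts of Ma and Xu, which vanish on mod $p$ homology. We also do not treat odd primes. The prime $2$ is essential in Lemma~\ref{lem:root} and in Section~\ref{sec:real}.
\end{remark}

\smallskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:classes} constructs the periodic family, and Section~\ref{sec:real} detects it in $M_nS$. Section~\ref{sec:size} proves the cohomological bound, which Section~\ref{sec:survival} uses to return to finite spectra. Section~\ref{sec:proofs} deduces the results stated above.

\section{Periodic classes from higher roots of unity}\label{sec:classes}

\subsection{Conventions}

From now on spectra are $2$-local, $n\geq2$, and $DX$ is the dual of $X$. We write $I_n=(2,v_1,\ldots,v_{n-1})$ and
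\[
 C_{n-1}^fS=\fib(S\to L_{n-1}^fS),\qquad
 M_n^fS=L_n^fC_{n-1}^fS,\qquad
 M_nS=L_nC_{n-1}^fS=\fib(L_nS\to L_{n-1}S).
\]
We take for $E(n)$ the Landweber exact spectrum underlying $E\R(n)=BP\R\langle n\rangle[\bar v_n^{-1}]$. Then
\[
 E(n)_*M_n^fS=E(n)_*M_nS=\Sigma^{-n}E(n)_*/(2^\infty,v_1^\infty,\ldots,v_{n-1}^\infty).
\]
A class in $\pi_*M_nS$ is \emph{visible} if its Hurewicz image in this group is nonzero.

\begin{definition}
A \emph{test complex} is a finite connective spectrum $F$ with $\pi_0F\cong\Z/2$ and $4\cdot\id_F=0$. We denote the generator of $\pi_0F$ by $\epsilon:S\to F$. A class $x\in\pi_kX$ \emph{extends over $F$} if it factors through $\Sigma^k\epsilon$.
\end{definition}

For example, $H^{(d)}\wedge S/2$ is a test complex for $d\geq1$. The unit of $H$ extends over every test complex.

\subsection{The fundamental class}

Put $K=\Sigma^\infty K(\Z/2,n)$, and let $\iota\in\pi_nK$ be the generator.

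\begin{lemma}\label{lem:root}
The spectrum $K$ is $L_{n-1}^f$-acyclic, and $L_n^fK\simeq M_n^fS$.
\end{lemma}
\begin{proof}
The spectrum $K$ is $T(i)$-acyclic for $0\leq i<n$ by \cite[Theorem~E]{CSY1}. By \cite{CSY2}, the augmentation splits the $T(n)$-local group algebra of $K(\Z/p,n)$ as a product $S_{T(n)}\times S_{T(n)}[\omega_p^{(n)}]$, and the second factor is a Galois extension of $S_{T(n)}$ with group $(\Z/p)^\times$. This group is trivial for $p=2$, so $L_{T(n)}K\simeq S_{T(n)}$. Finally, an $L_n^f$-local and $L_{n-1}^f$-acyclic spectrum $X$ is recovered from its $T(n)$-localization as $C_{n-1}^fS\wedge L_{T(n)}X$.
\end{proof}

The next lemma is a weak form of the theorem of Ravenel and Wilson~\cite{RW} on the annihilator of $\iota$. We give a short proof.

\begin{lemma}\label{lem:iota}
The Hurewicz image of $\iota$ in $E(n)_nK$ is nonzero.
\end{lemma}
\begin{proof}
Put $r=2^{n+1}-2$ and $\Gamma X=C_{n-1}^fS\wedge X$. For $X=BP$ and $X=BP\langle n-1\rangle$ we have $\pi_*\Gamma X=\Sigma^{-n}X_*/(2^\infty,\ldots,v_{n-1}^\infty)$. The highest nonzero homotopy group of $\Sigma^r\Gamma BP\langle n-1\rangle$ is thus $\Z/2^\infty$, in degree $n$. Hence there is a map
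\[
 K\longrightarrow\Sigma^nH\longrightarrow\Sigma^r\Gamma BP\langle n-1\rangle
\]
that is nonzero on $\iota$.

By Lemma~\ref{lem:root}, $[K,\Gamma X]=[K,X]$ for every $X$. Wilson's splitting theorem~\cite{Wil} says that $BP^j(Z)\to BP\langle n-1\rangle^j(Z)$ is onto for every space $Z$ and every $j\leq r$. The displayed map therefore lifts to $\Sigma^r\Gamma BP$. This is a $BP$-module whose homotopy has no $v_n$-torsion, so $\iota\in BP_nK$ is not $v_n$-torsion.

A comodule $N$ satisfies $E(n)_*\otimes_{BP_*}N=0$ only if it is $v_n$-torsion~\cite{JY}. Apply this to the cyclic subcomodule $BP_*\iota\subset BP_*K$ and use Landweber exactness.
\end{proof}

\begin{proposition}\label{prop:family}
Let $F$ be a test complex of dimension less than $n$, and let $c\geq0$. There are a finite spectrum $W$ of type $n$, a map $W\to C_{n-1}^fS$, a positive multiple $\delta$ of $2^{c+1}$, and classes
\[
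 z_N\in\pi_{n+N\delta}W\qquad(N\gg0)
\]
such that each $z_N$ extends over $F$ and has visible image in $\pi_*M_nS$.
\end{proposition}
\begin{proof}
The fiber of $K\to\Sigma^nH$ is $(2n-1)$-connected, so $\iota$ extends over $F$. Lemma~\ref{lem:root} now gives a map $\Sigma^nF\to M_n^fS$. Its restriction to the bottom cell is visible by Lemma~\ref{lem:iota}.

The spectrum $C_{n-1}^fS$ is a filtered colimit of finite spectra of type at least $n$. Our map therefore factors through $L_n^fW$ for one of them, and $W$ has type exactly $n$ because the map is nonzero. By the periodicity theorem, $L_n^fW=v^{-1}W$ for a $v_n$-self map $v:\Sigma^\delta W\to W$. After passing to an iterate, we may assume that $2^{c+1}$ divides $\delta$ and that $v$ acts on $E(n)_*W$ as a power of $v_n$; see \cite{HS} and \cite[Section~4]{HSt}.

For large $N$, the composite of $\Sigma^nF\to v^{-1}W$ with $v^N$ lifts to a map $\Sigma^{n+N\delta}F\to W$. Let $z_N$ be its restriction to the bottom cell. The Hurewicz image of $z_N$ in $E(n)_*M_nS$ is a power of the unit $v_n$ times that of $\iota$.
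\end{proof}

\section{Detection by Real bordism}\label{sec:real}

Let $\sigma$ be the sign representation of $C_2$, let $\rho=1+\sigma$, and let $M\R$ be Real bordism. Its geometric fixed points are $MO$, as a ring spectrum~\cite{HK}. For an integer $b$, put
\[
 T_b=\bigl(M\R\wedge S^{b(\sigma-1)}\bigr)_{hC_2}.
\]
The unit of the underlying spectrum defines a \emph{bottom class} in $\pi_0T_b$. If $b$ is odd, this class generates $\pi_0T_b\cong\Z/2$.

\begin{lemma}\label{lem:bottom}
For every test complex $F$ there is an integer $c\geq1$ such that the bottom class of $T_b$ extends over $F$ whenever $b\equiv-1\pmod{2^c}$.
\end{lemma}
\begin{proof}
First let $b=-1$. The isotropy separation sequence of $X\wedge S^{-\sigma}$ has a natural boundary map
\[
 \partial_X:\Phi^{C_2}X\longrightarrow\Sigma(X\wedge S^{-\sigma})_{hC_2}.
\]
For $X=S$, it induces a homomorphism $\Z_{(2)}\to\pi_{-1}\R P_{-1}^\infty=\Z/2$. If this were zero, some equivariant map $S^0\to S^{-\sigma}$ would have odd degree on geometric fixed points. Its composite with $S^{-\sigma}\to S^0$ would be an element of the Burnside ring with underlying degree zero and odd fixed-point degree, which is impossible.

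By naturality, $\partial_{M\R}:MO\to T_{-1}$ sends the unit to the bottom class. The unit of $MO$ factors through the unit of $H$, by Thom's theorem. So the bottom class of $T_{-1}$ extends over $F$.

Since $F$ is finite, the extension factors through
\[
 \bigl(S(m\sigma)_+\wedge M\R\wedge S^{1-\sigma}\bigr)_{hC_2}
\]
for some $m\geq2$. This spectrum also has $\pi_0\cong\Z/2$. The class $\sigma-1$ has $2$-power order in $KO(\R P^{m-1})$, so for large $c$ there is an equivariant equivalence $S(m\sigma)_+\wedge S^{2^c(\sigma-1)}\simeq S(m\sigma)_+$. When $b\equiv-1\pmod{2^c}$, the displayed spectrum therefore maps to $T_b$ by a map that is an isomorphism on $\pi_0$.
\end{proof}

\begin{proposition}[Indecomposability]\label{prop:detect}
Let $F$ and $c$ be as in Lemma~\ref{lem:bottom}, and suppose that
\[
 n+k\equiv-2\pmod{2^{c+1}}.
\]
Then every visible class $x\in\pi_kM_nS$ has nonzero image in $\pi_k(F\wedge M_nS)$.
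\end{proposition}
\begin{proof}
Let $B=BP\R\langle n\rangle$. This is an $M\R$-module with classes $\bar v_i\in\pi^{C_2}_{(2^i-1)\rho}B$ lifting the $v_i$. Write $\Gamma_{\mathfrak a}$ for derived $\mathfrak a$-power torsion. Greenlees and Meier \cite[Theorem~1.1]{GM} identify the Anderson dual of $B$ as
\[
 \Z_{(2)}^B\simeq\Sigma^{\gamma}\,\Gamma_{(\bar v_1,\ldots,\bar v_n)}B,
 \qquad \gamma=(2^{n+1}-n-2)\rho+n+2-2\sigma.
\]
We use only the underlying Borel equivalence, and work with Borel $C_2$-spectra for the rest of the proof. Let $\I$ be the Brown--Comenetz dual of the sphere, with trivial action, and write $\I X$ for the function spectrum of maps $X\to\I$. Taking $2$-power torsion gives
\[
 \Sigma\,\Gamma_{(2,\bar v_1,\ldots,\bar v_n)}B\simeq\Sigma^{-\gamma}\I B.
\]

Put $M=\Gamma_{(2,\bar v_1,\ldots,\bar v_{n-1})}B[\bar v_n^{-1}]$. Its underlying spectrum is $M_nE(n)$. The natural maps from $M_nS\wedge M$ to $L_nS\wedge M\simeq M$ and to $M_nS\wedge E\R(n)$ are underlying equivalences. Hence the Hurewicz map refines to an equivariant map $M_nS\to M$, where $M_nS$ has trivial action. For $j\geq0$, consider the composite
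\[
 M_nS\longrightarrow M\xrightarrow{\ \bar v_n^{-j}\ }\Sigma^{j(2^n-1)\rho}M
 \longrightarrow\Sigma^{j(2^n-1)\rho-\gamma}\I B.
\]
The last map is the boundary map of $\bar v_n$-localization. On underlying homotopy it is the quotient by the submodule in which $v_n$ has nonnegative exponent. Since $x$ is visible, the composite is nonzero on $x$ for large $j$.

The image of $x$ is then a nonzero character of a homotopy group of $BP\langle n\rangle$. It is nonzero on some monomial in the $v_i$. The corresponding monomial in the $\bar v_i$ defines a map to $B$ from a suspension of $M\R$ by a multiple of $\rho$. By adjunction we obtain an equivariant map
\[
 \phi:M\R\wedge S^{\beta}\wedge M_nS\longrightarrow\I,
 \qquad\beta=r\rho+n+2-2\sigma,
\]
for some $r\in\Z$, whose underlying map is nonzero on $1\wedge x$. In particular $\dim\beta=-k$, so $2r+n=-k$. The coefficient of $\sigma$ in $\beta$ is
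\[
 b=r-2=-\frac{n+k}{2}-2\equiv-1\pmod{2^c}.
\]

The actions on $M_nS$ and $\I$ are trivial, so $\phi$ descends to a map $\Sigma^{-k}T_b\wedge M_nS\to\I$. By Lemma~\ref{lem:bottom}, we get a map $\Sigma^{-k}F\wedge M_nS\to\I$ that is nonzero on $\epsilon\wedge x$.
\end{proof}

\section{The size of stabilizer cohomology}\label{sec:size}

Let $E$ be Morava $E$-theory of height $n$, with extended stabilizer group $\G_n$. For a $BP_*BP$-comodule $N$, abbreviate $\Ext_{BP_*BP}(BP_*,N)$ to $\Ext(N)$. Throughout this section, $c\geq2$ is an arbitrary integer and $J$ is an invariant ideal of the form
\[
 J=\bigl(2,v_1^{2^{c_1}},\ldots,v_{n-1}^{2^{c_{n-1}}}\bigr),
 \qquad 0\leq c_1\leq\cdots\leq c_{n-1}\leq c.
\]

\begin{theorem}\label{thm:size}
For each $s\geq0$ there is a constant $C$, depending only on $n$ and $s$, such that
\[
 \dim_{\F_2}H^s(\G_n;E_t/J)\leq c^C\qquad(t\in\Z).
\]
\end{theorem}

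The length of $E_t/J$ can be exponential in $c$, so the theorem asserts a large amount of cancellation. We first prove a bound for $\Ext(BP_*/2)$ and then compare it with stabilizer cohomology in a controlled range of degrees.

\subsection{A global bound}

The proof of the next proposition is a recursion along the Frobenius map, in the spirit of calculations in functor cohomology~\cite{FLS}.

\begin{proposition}\label{prop:global}
For each $s\geq0$ there is a constant $C$ such that
\[
 \dim\Ext^{s,2t}(BP_*/2)\leq\bigl(\log_2(t+4)\bigr)^C\qquad(t\geq0).
\]
\end{proposition}
\begin{proof}
We grade by \emph{weight}, which is half the internal degree. Let $G$ be the group scheme with coordinate ring $\F_2[t_1,t_2,\ldots]$ and coproduct $t_m\mapsto\sum_i t_i\otimes t_{m-i}^{2^i}$, where $t_0=1$. Let $P$ be the representation with basis $x_0,x_1,\ldots$ and coaction
\begin{equation}\label{eq:coaction}
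 x_m\longmapsto\sum_{i=0}^m x_i\otimes t_{m-i}^{2^i}.
\end{equation}
Both $x_i$ and $t_i$ have weight $2^i-1$. Put $P'=P/\langle x_0\rangle$. Filtering the cobar complex by powers of $(v_1,v_2,\ldots)$, as in the algebraic Novikov spectral sequence \cite[Sections~4.3--4.4]{Rav}, gives
\begin{equation}\label{eq:novikov}
 \dim\Ext^{s,2t}(BP_*/2)\leq\sum_{m\geq0}\dim H^s(G;\Sym^mP')_t.
\end{equation}
Define $h(s,m,t)=\dim H^s(G;\Sym^mP)_t$, with the value zero unless $s$, $m$, and $t$ are nonnegative integers. Note that $h(s,m,0)\leq1$.

\smallskip
\noindent\emph{The Frobenius kernel.}
The Frobenius kernel $G_1$ has as coordinate ring the exterior algebra on the primitive elements $t_i$. Thus $H^*(G_1)=\F_2[h_1,h_2,\ldots]$, with $h_i$ of weight $2^i-1$. Frobenius identifies $G/G_1$ with $G$, with weights doubled. By \eqref{eq:coaction}, $\Sym^mP'$ is the Frobenius twist of $\Sym^mP$ with weights raised by $m$. Each $H^q(G_1)$ is filtered by trivial representations of $G/G_1$, one for each monomial $\mu$ of degree $q$ in the $h_i$. Writing $\|\mu\|$ for the weight of $\mu$, we get
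\begin{equation}\label{eq:twisted}
 \dim H^a\bigl(G/G_1;\Sym^mP'\otimes H^q(G_1)\bigr)_t
 \leq\sum_{\deg\mu=q}h\Bigl(a,m,\frac{t-m-\|\mu\|}2\Bigr).
\end{equation}
The group $G_1$ acts trivially on $P'$, so the Lyndon--Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:first-step}
 \dim H^s(G;\Sym^mP')_t\leq\sum_{q=0}^s\ \sum_{\deg\mu=q}
 h\Bigl(s-q,m,\frac{t-m-\|\mu\|}2\Bigr).
\end{equation}

On $P$, the group $G_1$ acts by $x_i\mapsto x_i+x_0t_i$ for $i\geq1$. Hence $H^*(G_1;\Sym P)$ is the cohomology of $\Sym P\otimes\F_2[h_1,h_2,\ldots]$ with differential $x_0d_0$, where $d_0=\sum_{i\geq1}h_i\,\partial/\partial x_i$. In degree zero it is $\F_2[x_0,x_1^2,x_2^2,\ldots]$. So $H^0(G_1;\Sym^mP)$ is the Frobenius twist of $\Sym^{\lfloor m/2\rfloor}P$.

The differential $d_0$ is exact in positive degrees, so $x_0$ annihilates $H^q(G_1;\Sym P)$ for $q\geq1$. For these $q$, the sequence $0\to\Sym^{m-1}P\to\Sym^mP\to\Sym^mP'\to0$ therefore yields short exact sequences of $G/G_1$-representations
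\[
 0\to H^q(G_1;\Sym^mP)\to\Sym^mP'\otimes H^q(G_1)\to H^{q+1}(G_1;\Sym^{m-1}P)\to0.
\]
They splice to a resolution of $H^q(G_1;\Sym^mP)$ with $l$-th term $\Sym^{m-l}P'\otimes H^{q+l}(G_1)$. Combining this with \eqref{eq:twisted} and the Lyndon--Hochschild--Serre spectral sequence, we obtain
\begin{equation}\label{eq:recursion}
 \begin{aligned}
 h(s,m,t)\leq{}&h\bigl(s,\lfloor m/2\rfloor,t/2\bigr)\\
 &+\sum_{q=1}^s\sum_{l=0}^{s-q}\sum_{\deg\mu=q+l}
 h\Bigl(s-q-l,\ m-l,\ \frac{t-m+l-\|\mu\|}2\Bigr).
 \end{aligned}
\end{equation}

\smallskip
\noindent\emph{Counting.}
Apply \eqref{eq:first-step} once, and then apply \eqref{eq:recursion} until the weight is zero. Call the resulting sequence of choices of terms a \emph{path}. The choices do not involve $m$.

Put $\lambda=\log_2(t+4)$. Each step at least halves the weight, so a path has $O(\lambda)$ steps. A choice from the second line of \eqref{eq:recursion} lowers the cohomological degree, so at most $s$ such choices occur. For each of them, and for the first step, there are $O(\lambda^s)$ options with $\|\mu\|\leq t$. The number of paths is therefore bounded by a power of $\lambda$.

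Fix a path and let the initial value of $m$ vary. After each step, the second argument of $h$ is a nondecreasing function of $m$, and the third is a strictly decreasing function of $m$. This holds after \eqref{eq:first-step} and is preserved by every term of \eqref{eq:recursion}. So the path ends in weight zero for at most one $m$, and it contributes at most $1$ to the sum in \eqref{eq:novikov}.
\end{proof}

\subsection{Clearing denominators}

Say that a comodule has \emph{size $b$} if it is free over $BP_*$ on a finite basis in degrees between $0$ and $2^b$. For such an $N$, Morava's change of rings theorem~\cite{Dev95} gives a natural isomorphism
\begin{equation}\label{eq:morava}
 \Ext^{s,*}(v_n^{-1}N/J)\cong H^s(\G_n;E_*\otimes_{BP_*}N/J).
\end{equation}
In the next two lemmas, $C$ depends only on $n$.

\begin{lemma}\label{lem:poles}
If $N$ has size $b\geq c$, then every primitive of $v_n^{-1}N/J$ of degree at least $2^{Cb}$ lies in $N/J$.
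\end{lemma}
\begin{proof}
The module $v_n^{-1}N/J$ has a basis of monomials $e\prod_iv_i^{k_i}$, where $e$ is a basis element of $N$, $k_n\in\Z$, and $k_i<2^{c_i}$ for $i<n$. Call $\sum_ik_i$ the \emph{order} of the monomial. The coaction does not lower order. The part of lowest order in a primitive $x$ is thus invariant for the associated graded coaction, which is given on the $v_i$ by \eqref{eq:coaction}.

Filter the associated graded comodule first by powers of $I_n$, and then by the internal degree of the elements $e\prod_{i<n}v_i^{k_i}$. These elements have degree at most $d=2^{b+n+2}$. The quotients are sums of shifts of $\F_2[v_n^{\pm1},v_{n+1},\ldots]$. The invariants of this ring are $\F_2[v_n^{\pm1}]$: if $v_{n+l}$ is the last variable in a polynomial, then the polynomial is moved by the substitution $v_{n+l}\mapsto v_{n+l}+v_nt_l^{2^n}$.

Hence the lowest part of $x$ contains a monomial free of $v_{n+1},v_{n+2},\ldots$. If $x$ has degree $t$, this monomial has order at least $(t-d)/|v_n|$, and so does every monomial of $x$. For any one of them, put $k_+=\sum_{i>n}k_i$. Since $|v_i|\geq2|v_n|$ for $i>n$,
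\[
 k_n+k_+\geq\frac{t-d}{|v_n|}-n2^b,\qquad k_n+2k_+\leq\frac{t}{|v_n|}.
\]
Thus $k_n\geq(t-2d)/|v_n|-n2^{b+1}$, which is nonnegative for $t\geq2^{Cb}$.
\end{proof}

\begin{lemma}\label{lem:efface}
If $N$ has size $b\geq c$, there is a comodule $N'$ of size $Cb$, with a primitive basis element $1$ of degree zero, such that
\[
 \Ext^s(v_n^{-1}N/J)\longrightarrow\Ext^s\bigl(v_n^{-1}(N\otimes N')/J\bigr)
\]
is zero for all $s\geq1$.
\end{lemma}
\begin{proof}
Let $\mathcal O$ be the endomorphism ring of the Honda formal group over $\F_{2^n}$, with uniformizer $\Pi$, and put $U_l=1+\Pi^l\mathcal O$. Restriction from $\G_n$ to the Sylow subgroup $U_1$ is injective on the groups \eqref{eq:morava}, by Galois descent. It suffices to prove the vanishing for $U_1$.

We claim that $U_{nb}=1+2^b\mathcal O$ acts trivially on $E_*\otimes N/J$. Over $E_0/J$, the $b$-th Frobenius twist of the universal deformation is pulled back from the residue field. For $\varphi\in\mathcal O$, the composite $\mathrm{Ver}^b\circ\varphi^{(2^b)}\circ\mathrm{Frob}^b$ is therefore an endomorphism of the deformation that lifts $2^b\varphi$. It is a power series in $x^{2^b}$. So $1+2^b\varphi$ lifts to an automorphism congruent to the identity modulo $x^{2^b}$. It thus acts trivially on $E_*/J$, and its coordinates $t_i$ vanish for $i<b$. The coaction on a basis of $N$ involves no other $t_i$, which proves the claim.

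The group $U_{nb}$ is uniform, so its mod $2$ cohomology is the exterior algebra on $H^1$, by Lazard~\cite{Laz}. Its Frattini subgroup is $U_m$, where $m=n(b+1)$. It follows that restriction to $U_m$ annihilates $H^s(U_1;E_*\otimes N/J)$ for $s\geq1$.

Now consider the action of $U_1$ on $E_*\otimes_{BP_*}BP_*BP=E_*[t_1,t_2,\ldots]$. Modulo $I_n$, the subgroup $U_l$ fixes $E_*$ and $t_1,\ldots,t_{l-1}$. The quotient $U_l/U_{l+1}\cong\F_{2^n}$ translates $t_l$ through all $\F_{2^n}$-multiples of a unit. Since $\sum_{a\in\F_{2^n}}(t+a)^{2^n-1}=1$, a unit multiple $g_0$ of $\prod_{l<m}t_l^{2^n-1}$ is fixed by $U_m$ and has trace $1$ over $U_1/U_m$, both modulo $I_n$. The element $g=g_0^{2^c}$ has the same two properties modulo $J$.

Let $N'\subset BP_*BP$ be the subcomodule spanned by the monomials in the $t_i$ of degree at most $2^{c+n+m+1}$. It has size $Cb$, and $g\in E_*\otimes N'/J$. For a cohomology class $x$ of positive degree,
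\[
 x\otimes1=x\otimes\operatorname{tr}_{U_m}^{U_1}(g)
 =\operatorname{tr}_{U_m}^{U_1}\bigl(\operatorname{res}(x)\otimes g\bigr)=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Start with $N_0=BP_*$, which has size $c$. Using Lemma~\ref{lem:efface}, define $N_{i+1}=N_i\otimes(N_i'/BP_*)$. Then $N_s$ has size $O(c)$, with a constant depending only on $n$ and $s$. The iterated connecting homomorphism
\[
 \Ext^0(N_s/J)\longrightarrow\Ext^s(BP_*/J)
\]
becomes surjective when $v_n$ is inverted in the coefficients. By Lemma~\ref{lem:poles}, there is a constant $C'$ such that
\[
 \Ext^{s,t}(BP_*/J)\longrightarrow\Ext^{s,t}(v_n^{-1}BP_*/J)\cong H^s(\G_n;E_t/J)
\]
is onto for $t\geq2^{C'c}$. The target is periodic in $t$, because $v_n^{2^c}$ is invariant modulo $J$. We may therefore assume that $2^{C'c}\leq t\leq2^{C'c}+2^c|v_n|$.

The long exact sequences for the generators of $J$ bound the dimension of the source by a sum of $2^{n-1}$ terms $\dim\Ext^{s',t'}(BP_*/2)$, with $s'<s+n$ and $t'\leq t$. Proposition~\ref{prop:global} completes the proof.
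\end{proof}

\section{Survival to finite spectra}\label{sec:survival}

\begin{theorem}\label{thm:survival}
Let $F$ be a test complex, and let $W\to C_{n-1}^fS$ be a map from a finite spectrum of type $n$. The set of $k>0$ for which some class in $\pi_k(F\wedge W)$ is nonzero in $\pi_k(F\wedge M_nS)$ but zero in $\pi_kL_{K(n)}F$ has density zero.
\end{theorem}

We will show that such a class gives rise to a long $v_i$-tower, for some $i<n$, in the homotopy of a generalized Moore spectrum. Theorem~\ref{thm:size} leaves room for very few long towers. The argument requires Moore spectra with controlled exponents, which we construct $K(n)$-locally.

\subsection{Moore towers}

Until the end of this section we work in the thick subcategory generated by $\hS=L_{K(n)}S$. Smash products, duals, and $E$-homology are $K(n)$-local. Each object $X$ has a convergent spectral sequence
\[
 H^s(\G_n;E_tX)\Longrightarrow\pi_{t-s}X,
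\]
which is multiplicative when $X$ is a ring~\cite{DH,BH}. The map $\hS\to E$ is descendable, by a theorem of Hopkins and Ravenel; see \cite[Proposition~10.10]{Mat}. So there is an integer $R$, independent of $X$, such that $d_r=0$ for $r>R$ and $E_\infty^{s,*}=0$ for $s\geq R$. In particular,
\begin{equation}\label{eq:nil}
 \text{if $w\in\pi_*(X\wedge DX)$ has zero Hurewicz image, then $w^R=0$.}
\end{equation}

\begin{definition}
An object $X$ has \emph{level $(e,b)$ below $i$} if $2^e\cdot\id_X=0$ and $v_j^{2^b}$ acts as zero on the $E$-module $E\wedge X$ for $1\leq j<i$. When $i=n$, we just say that $X$ has \emph{level $(e,b)$}.
\end{definition}

The next lemma is the usual argument with $p$-th powers from~\cite{HS}. The horizontal vanishing line makes it quantitative.

\begin{lemma}\label{lem:selfmap}
If $1\leq i<n$ and $X$ has level $(e,b)$ below $i$, then $X$ has a self-map with Hurewicz image $v_i^{2^{b+e(R+1)}}\in E_*(X\wedge DX)$.
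\end{lemma}
\begin{proof}
The element $v_i^{2^{b+e}}$ is invariant modulo $(2^e,v_1^{2^b},\ldots,v_{i-1}^{2^b})$. It defines a central class $x$ on the zero line of the spectral sequence of $X\wedge DX$. That spectral sequence is annihilated by $2^e$. If a power of $x$ survives to some page, its $2^e$-th power survives to the next page, by the Leibniz rule. So $x^{2^{eR}}$ is a permanent cycle.
\end{proof}

A \emph{Moore tower with parameters $(e,b,\ell)$} consists of objects
\[
 V_1=\hS/2^e,\qquad V_{i+1}=\cofib\bigl(w_i^{2^\ell}\bigr)\quad(1\leq i<n),
\]
where $w_i$ is a self-map of $V_i$ with Hurewicz image $v_i^{2^{b_i}}$ and $b\leq b_1\leq\cdots\leq b_{n-1}$. If $V_i$ has level $(e',b')$ below $i$ and $b'\leq b_i$, then $V_{i+1}$ has level $(2e',b_i+\ell+1)$ below $i+1$. Lemma~\ref{lem:selfmap} thus constructs such a tower by induction, with
\begin{equation}\label{eq:level}
 b_{n-1}+\ell<b^*,\qquad V_n\text{ of level }(2^ne,b^*),\qquad b^*=b+n\ell+O(1).
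\end{equation}
The implied constant depends only on $n$ and $e$. We always use towers satisfying \eqref{eq:level}.

\begin{lemma}\label{lem:tower}
Consider Moore towers with parameters $(e,b,\ell)$.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2em]
\item If $X$ has level $(e,b)$, then $1\wedge w_i^R$ is null on $X\wedge V_i$. If also $2^\ell\geq R$, then $X\to X\wedge V_n$ is split injective.
\item We have $L_{n-1}DV_n=0$. There is a constant $C$, depending only on $n$ and $e$, such that every group $\pi_kDV_n$ has length at most $(b+\ell+2)^C$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $1\wedge w_i$ has zero Hurewicz image, so the first claim of (1) follows from \eqref{eq:nil}. If $2^\ell\geq R$, each of the maps $X\to X\wedge V_1\to\cdots\to X\wedge V_n$ is the inclusion into the cofiber of a null map.

For (2), the dual of $w_i$ also acts by $v_i^{2^{b_i}}$. So $E_*DV_n$ is a shift of
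\[
 E_*/\bigl(2^e,v_1^{2^{b_1+\ell}},\ldots,v_{n-1}^{2^{b_{n-1}+\ell}}\bigr).
\]
This is finite in each degree. Hence $DV_n$ is compact in the $K(n)$-local category and is $L_{n-1}$-acyclic \cite[Theorem~8.5]{HSt}. The module is also an extension of $e$ copies of a module $E_*/J$ as in Section~\ref{sec:size}, with $c=b^*+2$. Apply Theorem~\ref{thm:size} in cohomological degrees $s<R$.
\end{proof}

\subsection{The density estimate}

\begin{lemma}\label{lem:count}
Let $P_*$ be a graded abelian group with every $P_k$ of length at most $\Lambda$, and let $w$ be an endomorphism of degree $a>0$. The set of $k$ for which $P_k$ has a nonzero element that is divisible by $w^m$ and killed by $w^R$ has upper density at most $R\Lambda/m$.
\end{lemma}
\begin{proof}
Let $T$ be the corresponding set with $R$ replaced by $1$. Multiplying by powers of $w$ shows that the set in question is covered by $R$ translates of $T$. If $k+ia\in T$ with $0\leq i<m$, then $\ker w^i$ is strictly smaller than $\ker w^{i+1}$ on $P_k$. So at most $\Lambda$ of the integers $k,k+a,\ldots,k+(m-1)a$ lie in $T$.
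\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:survival}]
Put $Y=L_{K(n)}F$ and $A_0=L_{K(n)}(F\wedge W)$, and let $\alpha:A_0\to Y$ be the given map. There is a fiber sequence $F\wedge M_nS\to Y\to L_{n-1}Y$. Thus every map to $Y$ from an $L_{n-1}$-acyclic object lifts uniquely to $F\wedge M_nS$. Write $\widetilde\alpha$ for the lift of $\alpha$. It suffices to show that
\[
 T=\{k>0:\text{some $z\in\pi_kA_0$ has $\alpha z=0$ and $\widetilde\alpha z\neq0$}\}
\]
has density zero.

Choose $b$ so that $A_0$ has level $(2,b)$, and let $\ell$ be large. Let $V_\bullet$ be a Moore tower with parameters $(2,b,\ell)$. Both $A_0$ and $V_n$ have level $(2^{n+1},b^*)$, where $b^*=O(\ell)$. Let $V'$ be the last term of a second tower, with parameters $(2^{n+1},b^*,\ell)$. Form the cofiber sequence
\[
 DV'\longrightarrow\hS\xrightarrow{\ \xi\ }Q.
\]
By Lemma~\ref{lem:tower}(1) and duality, $\xi$ is null after smashing with $A_0$ or with $V_n$.

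Define $A'=Y\wedge\fib(\xi)$ and $A=Y\wedge\fib(\xi\wedge\xi)$. There is a cofiber sequence
\[
 Y\wedge DV'=A'\longrightarrow A\longrightarrow Y\wedge Q\wedge DV'.
\]
So $A$ is $L_{n-1}$-acyclic. Each $A\wedge V_i$ is built from shifts of $DV'$, in a number that is bounded independently of $\ell$. By Lemma~\ref{lem:tower}(2), there is a constant $C$, independent of $\ell$, such that
\begin{equation}\label{eq:length}
 \operatorname{length}\pi_k(A\wedge V_i)\leq\ell^C\qquad(k\in\Z,\ 1\leq i\leq n).
\end{equation}

Since $A_0\wedge\xi=0$, the map $\alpha$ lifts to $A'$. Let $\beta:A_0\to A'\to A$ be the composite. Take $k\in T$ and a class $z$ as in the definition of $T$. By uniqueness of lifts, $\widetilde\alpha$ factors through $\beta$, so $\beta z\neq0$. As $4\cdot\id_A=0$, the image of $\beta z$ in $\pi_k(A\wedge V_1)$ is also nonzero.

On the other hand, $\alpha z=0$. So the image of $z$ in $\pi_kA'$ comes from $\Sigma^{-1}Y\wedge Q$. The composite $\Sigma^{-1}Y\wedge Q\to A'\to A$ factors through
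\[
 1\wedge1\wedge\xi:\Sigma^{-1}Y\wedge Q\longrightarrow\Sigma^{-1}Y\wedge Q\wedge Q,
\]
which is null after smashing with $V_n$. Hence $\beta z$ maps to zero in $\pi_k(A\wedge V_n)$.

There is therefore an index $1\leq i<n$ such that the image $x$ of $\beta z$ in $\pi_k(A\wedge V_i)$ is nonzero and vanishes in $\pi_k(A\wedge V_{i+1})$. Then $x$ is divisible by $w_i^{2^\ell}$. It comes from $A_0\wedge V_i$, so it is killed by $w_i^R$, by Lemma~\ref{lem:tower}(1). Now \eqref{eq:length} and Lemma~\ref{lem:count} bound the upper density of $T$ by
\[
 nR\,\ell^C/2^\ell.
\]
The set $T$ does not depend on $\ell$, and this bound tends to zero as $\ell\to\infty$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:summand}]
For (1), let $F=H^{(d)}\wedge S/2$, and let $c$ be given by Lemma~\ref{lem:bottom}. Choose $n>\dim F$ with $n\equiv-1\pmod{2^c}$. Take the classes $z_N\in\pi_kW$ of Proposition~\ref{prop:family}, where $k=n+N\delta$. Let $y_N\in\pi_kS$ be the image of $z_N$ under $W\to C_{n-1}^fS\to S$. It extends over $F$, and hence over $H^{(d)}$.

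We have $n+k\equiv2n\equiv-2\pmod{2^{c+1}}$. By Proposition~\ref{prop:detect}, the class $\epsilon\wedge z_N\in\pi_k(F\wedge W)$ is nonzero in $\pi_k(F\wedge M_nS)$ for all large $N$. By Theorem~\ref{thm:survival}, it is nonzero in $\pi_kL_{K(n)}F$ for all $k$ in this arithmetic progression outside a set of density zero. For these $k$, the image of $y_N$ in $\pi_kF$ is nonzero. Since $\epsilon$ factors through $H^{(d)}$, so is its image in $\pi_kH^{(d)}$. These integers $k$ form a set of density $1/\delta$.

For (2), apply (1) with $d=w+1$ to obtain $y\in\pi_kS$, and put $P=\tau_{\geq k-w}S$. The extension of $y$ lifts to a map $\Sigma^kH^{(d)}\to P$. After truncation, it extends to a map $\Sigma^kH\to\tau_{\leq k+w}P$.

The class $y$ is nonzero in $\pi_k(H^{(d)}\wedge P)$, because it is nonzero in $\pi_kH^{(d)}$. This group injects into $H_k(P;\F_2)$ by connectivity. So some map $P\to\Sigma^kH$ is nonzero on $y$. That map factors through $\tau_{\leq k+w}P$. The composite $\Sigma^kH\to\tau_{\leq k+w}P\to\Sigma^kH$ is nonzero on $\pi_k$ and is therefore an equivalence. The groups of $P$ in this range are finite for $k>w$, so the $2$-local splitting is also an integral one.
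\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Localize at $2$. After a suspension, we may assume that there are classes $a\in H_0(X;\F_2)$ and $b\in H^0(Y;\F_2)$ with $\langle b,f_*a\rangle=1$. Since $X$ and $Y$ are finite, these are represented by maps
\[
 a:DH^{(d)}\longrightarrow X,\qquad b:Y\longrightarrow H^{(d)}
\]
for some $d\geq1$. The composite $bfa$ is an element of $\pi_0(H^{(d)}\wedge H^{(d)})\cong\Z/2$. It is nonzero, since its image in $\pi_0(H\wedge H)$ is $\langle b,f_*a\rangle$. So $bfa$ is the composite
\[
 DH^{(d)}\longrightarrow S\longrightarrow H^{(d)}
\]
of the projection onto the top cell and the inclusion of the bottom cell.

Let $y\in\pi_kS$ be as in Theorem~\ref{thm:summand}(1). Its extension over $H^{(d)}$ is adjoint to a lift $\widetilde y\in\pi_kDH^{(d)}$ of $y$. Then $bfa\widetilde y$ is the image of $y$ in $\pi_kH^{(d)}$, which is nonzero. Thus $\pi_k(f)$ is nonzero on $a\widetilde y$.
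\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $\pi_k(f)$ is surjective, then $Y\to\cofib(f)$ is zero on $\pi_k$. If $\pi_k(f)$ is injective, then $\fib(f)\to X$ is zero on $\pi_k$. Applying Theorem~\ref{thm:main} to these two maps proves (1).

For (2), take $m$ so large that $|v_m|$ exceeds the difference of the dimensions of any two cells of $X\vee Y$ by at least $2$. The Atiyah--Hirzebruch spectral sequences then collapse, and they identify $K(m)_*(f)$ with $K(m)_*\otimes H_*(f;\F_2)$. This is zero by Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BH} T.~Barthel and D.~Heard, \emph{The $E_2$-term of the $K(n)$-local $E_n$-Adams spectral sequence}, Topology Appl. \textbf{206} (2016), 190--214.

\bibitem{CSY1} S.~Carmeli, T.~M.~Schlank, and L.~Yanovski, \emph{Ambidexterity in chromatic homotopy theory}, Invent. Math. \textbf{228} (2022), 1145--1254.

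\bibitem{CSY2} S.~Carmeli, T.~M.~Schlank, and L.~Yanovski, \emph{Chromatic cyclotomic extensions}, Geom. Topol. \textbf{28} (2024); arXiv:2103.02471.

\bibitem{Dev90} E.~S.~Devinatz, \emph{$K$-theory and the generating hypothesis}, Amer. J. Math. \textbf{112} (1990), 787--804.

\bibitem{Dev95} E.~S.~Devinatz, \emph{Morava's change of rings theorem}, The \v{C}ech centennial, Contemp. Math. \textbf{181}, Amer. Math. Soc., 1995, 83--118.

\bibitem{Dev98} E.~S.~Devinatz, \emph{The generating hypothesis revisited}, Stable and unstable homotopy, Fields Inst. Commun. \textbf{19}, Amer. Math. Soc., 1998, 73--92.

\bibitem{DH} E.~S.~Devinatz and M.~J.~Hopkins, \emph{Homotopy fixed point spectra for closed subgroups of the Morava stabilizer groups}, Topology \textbf{43} (2004), 1--47.

\bibitem{FLS} V.~Franjou, J.~Lannes, and L.~Schwartz, \emph{Autour de la cohomologie de Mac Lane des corps finis}, Invent. Math. \textbf{115} (1994), 513--538.

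\bibitem{Freyd} P.~Freyd, \emph{Stable homotopy}, Proc. Conf. Categorical Algebra (La Jolla, 1965), Springer, 1966, 121--172.

\bibitem{GM} J.~P.~C.~Greenlees and L.~Meier, \emph{Gorenstein duality for Real spectra}, Algebr. Geom. Topol. \textbf{17} (2017), 3547--3619; arXiv:1607.02332.

\bibitem{HS} M.~J.~Hopkins and J.~H.~Smith, \emph{Nilpotence and stable homotopy theory II}, Ann. of Math. \textbf{148} (1998), 1--49.

\bibitem{Hovey} M.~Hovey, \emph{On Freyd's generating hypothesis}, Q. J. Math. \textbf{58} (2007), 31--45.

\bibitem{HSt} M.~Hovey and N.~P.~Strickland, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. \textbf{139} (1999), no.~666.

\bibitem{HK} P.~Hu and I.~Kriz, \emph{Real-oriented homotopy theory and an analogue of the Adams--Novikov spectral sequence}, Topology \textbf{40} (2001), 317--399.

\bibitem{JY} D.~C.~Johnson and Z.~Yosimura, \emph{Torsion in Brown--Peterson homology and Hurewicz homomorphisms}, Osaka J. Math. \textbf{17} (1980), 117--136.

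\bibitem{KP} D.~S.~Kahn and S.~B.~Priddy, \emph{Applications of the transfer to stable homotopy theory}, Bull. Amer. Math. Soc. \textbf{78} (1972), 981--987.

\bibitem{Laz} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{26} (1965).

\bibitem{LSWX} G.~Li, X.~D.~Shi, G.~Wang, and Z.~Xu, \emph{Hurewicz images of Real bordism theory and Real Johnson--Wilson theories}, Adv. Math. \textbf{342} (2019), 67--115.

\bibitem{Lin} W.~H.~Lin, \emph{On conjectures of Mahowald, Segal and Sullivan}, Math. Proc. Cambridge Philos. Soc. \textbf{87} (1980), 449--458.

\bibitem{MSXZ} S.~Ma, X.~D.~Shi, Z.~Xu, and S.~Zhang, \emph{Equivariant generating hypotheses for finite groups}, arXiv:2609.24390.

\bibitem{MX} S.~Ma and Z.~Xu, \emph{Generating hypotheses along the motivic deformation}, arXiv:2609.15253.

\bibitem{Mat} A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. \textbf{291} (2016), 403--541.

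\bibitem{Rav} D.~C.~Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, second ed., AMS Chelsea, 2004.

\bibitem{RW} D.~C.~Ravenel and W.~S.~Wilson, \emph{The Morava $K$-theories of Eilenberg--MacLane spaces and the Conner--Floyd conjecture}, Amer. J. Math. \textbf{102} (1980), 691--748.

\bibitem{SS} L.~Shepperson and N.~Strickland, \emph{Large self-injective rings and the generating hypothesis}, Algebra Number Theory \textbf{8} (2014), 257--302.

\bibitem{Wes} C.~Westerland, \emph{A higher chromatic analogue of the image of $J$}, Geom. Topol. \textbf{21} (2017), 1033--1093.

\bibitem{Wil} W.~S.~Wilson, \emph{The $\Omega$-spectrum for Brown--Peterson cohomology, Part II}, Amer. J. Math. \textbf{97} (1975), 101--123.

\end{thebibliography}
\end{document}
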